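\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddc}{dd^c}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Pluricanonical forms and K\"ahler--Einstein metrics]
{Integrable pluricanonical forms and existence theorems for complete K\"ahler--Einstein metrics on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Stein manifold carries a complete K\"ahler--Einstein metric of negative scalar curvature as soon as its integrable pluricanonical forms generate $1$-jets at every point. No background metric is assumed. The result applies to every Stein manifold with a Bergman metric, in particular to every hyperconvex manifold, and to pseudoconvex domains in $\mathbb C^n$ with a finite moment. For affine varieties the condition is also necessary. The main new estimate bounds the Wronskian of integrable pluricanonical forms on an arbitrary complete K\"ahler--Einstein manifold by a universal constant.
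\end{abstract}

\maketitle

\section{Introduction}

A basic problem of complex geometry is to decide, from the complex structure alone, whether a manifold carries a complete K\"ahler--Einstein metric of negative scalar curvature. For compact manifolds the answer is ampleness of the canonical bundle, by Aubin \cite{Aubin} and Yau \cite{Yau78}. For bounded domains in $\mathbb C^n$ it is pseudoconvexity, by Cheng--Yau \cite{CY} and Mok--Yau \cite{MY}. A general Stein manifold behaves differently. Its canonical bundle always has many sections, and yet $\mathbb C^n$ has no such metric. It is therefore natural to look for a growth condition on these sections which plays the role of ampleness.

The known existence theorems beyond bounded domains start from additional geometric data: a background metric with curvature bounds \cite{CY,WY20,Lee,Yin}, an embedding of a covering space in a negatively curved manifold \cite{WY18}, or a compactification with positive logarithmic canonical class \cite{RKob,TY,DV}. They leave open whether the metric exists on a Stein manifold with a Bergman metric, and even whether it exists on a hyperconvex manifold. This paper answers both questions.

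Throughout, $M$ is a connected Stein manifold of complex dimension $n$, and a \emph{K\"ahler--Einstein metric} is a K\"ahler metric with $\Ric(\omega)=-\omega$. A complete one is unique when it exists \cite{YauSchwarz}. We call $M$ \emph{hyperconvex} if it has a continuous plurisubharmonic function $\psi<0$ such that $\{\psi\le-\varepsilon\}$ is compact for all $\varepsilon>0$.

We begin with two special cases.

\begin{theorem}\label{thm-bergman}
Every Stein manifold on which the Bergman metric exists admits a complete K\"ahler--Einstein metric. In particular this holds for hyperconvex manifolds, and for Stein manifolds with a bounded strictly plurisubharmonic function.
\end{theorem}

In the theorem of Mok--Yau, boundedness can be replaced by an integral condition.

\begin{theorem}\label{thm-moment}
Let $\Omega\subset\mathbb C^n$ be a pseudoconvex domain whose Lebesgue measure satisfies
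\[
\int_\Omega(1+|z|)^\varepsilon\,d\lambda<\infty\quad\text{for some }\varepsilon>0 .
\]
Then $\Omega$ admits a complete K\"ahler--Einstein metric.
\end{theorem}

Such domains may contain entire curves, so they need not be Kobayashi hyperbolic.

Both theorems are instances of a criterion in terms of pluricanonical forms. A holomorphic section $s$ of $K_N^m$ on a complex manifold $N$ defines a measure $|s|^{2/m}$. As in Narasimhan--Simha \cite{NS} and Sakai \cite{Sakai}, put
\[
\|s\|=\Big(\int_N|s|^{2/m}\Big)^{m/2},\qquad
\mathcal A_m(N)=\{s\in H^0(N,K_N^m):\|s\|<\infty\}.
\]
If $s_j=f_j\,(dz)^m$ for $0\le j\le n$, where $dz=dz^1\wedge\dots\wedge dz^n$, the Wronskian
\[
W(s_0,\dots,s_n)=\det(f_j,\partial_1f_j,\dots,\partial_nf_j)_{0\le j\le n}\,(dz)^{\ell},\qquad \ell=m(n+1)+1,
\]
is a holomorphic section of $K_N^\ell$.

\begin{definition}
We denote by $M^+$ the set of points $x\in M$ such that, for some $m\geq 1$, the space $\mathcal A_m(M)$ generates $1$-jets at $x$. Equivalently, $W(s_0,\dots,s_n)(x)\ne0$ for some $s_0,\dots,s_n\in\mathcal A_m(M)$.
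\end{definition}

Our strategy is the one used by Yuan \cite{Yuan} for fully nonlinear conformal equations on complete noncompact manifolds. He solves the equation on an exhaustion and bounds all the solutions from above, on a fixed piece, by the solution that blows up on the boundary of that piece \cite{LN,AM}. This bound needs no hypothesis on the manifold, so the whole obstruction lies in the bound from below.

Here we exhaust $M$ by strictly pseudoconvex domains $M_c$, as was already done in \cite{CY,MY}, and take their Cheng--Yau metrics $\omega_c$. By the upper bound, the volume forms $V_c=\omega_c^n$ decrease to a possibly degenerate volume form $V_M$ which depends only on $M$. We set
\[
M^\circ=\{x\in M:V_M(x)>0\}.
\]
Two steps of \cite{Yuan} do not carry over.
\begin{itemize}
\item There the lower bound comes from a given subsolution. We have none.
\item There the lower bound implies completeness at once. A lower bound for a K\"ahler volume form does not bound lengths.
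\end{itemize}
For the second step we apply the boundary blow-up upper bound to a whole family of auxiliary equations, and deduce that metric balls of $\omega_c$ stay in a fixed compact set (Theorem \ref{thm-balls}). For the first we prove the following Schwarz lemma, which requires neither pseudoconvexity nor any lower bound for the volume of balls.

\begin{theorem}\label{thm-wronskian}
Let $(N,\omega)$ be a complete K\"ahler--Einstein manifold of dimension $n$, and let $s_0,\dots,s_n\in\mathcal A_m(N)$. Then
\[
\sup_N|W(s_0,\dots,s_n)|_\omega\le C(n,m)\,\|s_0\|\cdots\|s_n\| .
\]
\end{theorem}

The corresponding bound for a single form is false. On a hyperbolic annulus with core geodesic of length $l$, the form $s=dz/z$ has $\sup|s|_\omega/\|s\|$ of order $l^{-1/2}$ as $l\to0$.

We can now state the main result.

\begin{theorem}\label{thm-main}
Let $M$ be a Stein manifold.
\begin{enumerate}
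\item[(i)] $M^+\subset M^\circ$.
\item[(ii)] If $M^\circ\neq\emptyset$, then $M^\circ$ is open and connected, and its complement is pluripolar. On $M^\circ$ the metrics $\omega_c$ converge in $C^\infty_{loc}$ to a complete K\"ahler--Einstein metric with volume form $V_M$.
\item[(iii)] If $\int_MV_M<\infty$, then $M^+=M^\circ$.
\end{enumerate}
Thus $M$ admits a complete K\"ahler--Einstein metric if $M^+=M$. When $\int_MV_M<\infty$, this condition is also necessary.
\end{theorem}

Besides Theorems \ref{thm-bergman} and \ref{thm-moment}, we obtain the following.

\begin{corollary}\label{cor-finite}
A Stein manifold with a smooth volume form of finite total mass and negative Ricci form admits a complete K\"ahler--Einstein metric.
\end{corollary}

\begin{corollary}\label{cor-proj}
Every pseudoconvex domain $\Omega\subsetneq\mathbb{CP}^n$ with Lipschitz boundary admits a complete K\"ahler--Einstein metric.
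\end{corollary}

\begin{corollary}\label{cor-affine}
Let $M=X\setminus D$ be a smooth affine variety, where $X$ is a projective manifold and $D$ is a simple normal crossing divisor. Then $M$ admits a complete K\"ahler--Einstein metric if and only if, for some $m$, the linear system $|mK_X+(m-1)D|$ has no base point in $M$ and defines an immersion of $M$. Whenever $K_X+D$ is big, $M^+$ is a nonempty Zariski open set and carries a complete K\"ahler--Einstein metric of finite volume.
\end{corollary}

\begin{remark}
The Stein hypothesis cannot be omitted. For $n\ge2$ the punctured ball has a Bergman metric, but no complete K\"ahler--Einstein metric \cite{MY}. We do not know whether $M^+=M^\circ$ also holds when $\int_MV_M=\infty$.
\end{remark}

Section \ref{sec-pre} fixes notation and lists the tools we use. Section \ref{sec-balls} studies a family of Monge--Amp\`ere equations on strictly pseudoconvex domains. In Section \ref{sec-main} we establish the local zero order estimate and prove Theorems \ref{thm-wronskian} and \ref{thm-main}. Section \ref{sec-domains} contains the applications to domains and to the Bergman metric, and Section \ref{sec-affine} those to affine varieties.

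\section{Preliminaries}\label{sec-pre}

\subsection{Notation}
We write $\ddc=\sqrt{-1}\partial\bar\partial$, and $\beta=\ddc|z|^2$ in a chart. For a volume form $V=e^\varphi\beta^n$ we put $\ddc\log V=\ddc\varphi=-\Ric(V)$. Thus $\omega$ is K\"ahler--Einstein if and only if $\omega=\ddc\log\omega^n$.

The Riemannian metric of a K\"ahler form $\omega$ is normalized so that its Laplace--Beltrami operator is $\Delta=\tr_\omega\ddc$. If $\Ric(\omega)\ge-\omega$, its Ricci curvature is at least $-1$, and the Bochner formula gives
\begin{equation}\label{bochner}
\tfrac12\Delta|\nabla f|^2\ge|\nabla^2f|^2+\langle\nabla\Delta f,\nabla f\rangle-|\nabla f|^2 .
\end{equation}
Volumes are measured by $\omega^n$.

For $s=f(dz)^m$, the measure $|s|^{2/m}$ is $|f|^{2/m}\beta^n$, and $|s|_\omega^{2/m}=|s|^{2/m}/\omega^n$. We drop the subscript when the metric is clear. For a tuple $s=(s_0,\dots,s_n)$ put $|s|^2=\sum|s_j|^2$ and $W=W(s_0,\dots,s_n)$. Where $s\ne0$, let $F=[s_0:\dots:s_n]$ and $\gamma=F^*\omega_{FS}=\ddc\log\sum|f_j|^2$. A computation in normal coordinates gives
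\begin{equation}\label{wr}
|W|\le|s|\,|\nabla s|^n,\qquad
\gamma\le\frac{|\nabla s|^2}{|s|^2}\,\omega,\qquad
\gamma^n=\frac{|W|^2}{|s|^{2n+2}}\,\omega^n .
\end{equation}

\subsection{Some estimates under a lower Ricci bound}
Let $(N,\omega)$ be a complete K\"ahler manifold with $\Ric(\omega)\ge-\omega$. We use the Bishop--Gromov volume comparison and the Omori--Yau maximum principle freely. We also use the mean value inequality \cite{LS,SC}: if $f\ge0$ is smooth and $\Delta f\ge-Af$, then for every $p>0$
\begin{equation}\label{mv}
f(y)^p\le\frac{C(n,A,p)}{\Vol B(y,1)}\int_{B(y,1/2)}f^p\,\omega^n .
\end{equation}

The next estimate is standard; compare \cite[Proposition 2.1]{DS}.

\begin{lemma}\label{lem-grad}
If $\omega$ is K\"ahler--Einstein, $k\ge0$ and $s\in H^0(N,K_N^k)$, then
\[
|\nabla s|(y)\le C(n,k)\sup_{B(y,1)}|s| .
\]
\end{lemma}

\begin{proof}
The curvature of $K_N^k$ is the parallel form $k\omega$. Hence
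\begin{equation}\label{laps}
\Delta|s|^2=|\nabla s|^2-kn|s|^2,\qquad \Delta|\nabla s|^2\ge-C|\nabla s|^2 .
\end{equation}
Integrating the identity against the square of a Lipschitz cutoff function gives $\int_{B(y,1/2)}|\nabla s|^2\le C\int_{B(y,1)}|s|^2$. Now apply \eqref{mv} to $|\nabla s|^2$.
\end{proof}

Let $p_\tau(x,y)$ be the heat kernel, which has total mass one. For $\lambda\ge1$ put
\[
T\zeta(x)=\lambda\int_0^\infty e^{-\lambda\tau}\int_Np_\tau(x,y)\zeta(y)\,dy\,d\tau .
\]
This is integration against a probability measure depending on $x$. For smooth bounded $\zeta$, the function $T\zeta$ is the unique bounded solution of $f-\lambda^{-1}\Delta f=\zeta$.

\begin{lemma}\label{lem-res}
Let $\zeta$ be a smooth bounded function, and let $Y$ be a smooth vector field with $Y$ and $\dv Y$ bounded. Then
\[
|\nabla T\zeta|\le C(n,\lambda)\sup|\zeta|,\qquad |T(\dv Y)|\le C(n,\lambda)\sup|Y| .
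\]
\end{lemma}

\begin{proof}
Let $\nabla$ act on either variable of $p=p_\tau(x,y)$. The Li--Yau inequality \cite{LY} states that
\[
|\nabla p|^2/p\le2\partial_\tau p+C(1+\tau^{-1})p .
\]
Integrate first over $\tau\in[r,2r]$ and then over $y$. The first term on the right contributes zero, so $\int_r^{2r}\int_N|\nabla p|^2/p\le C(1+r)$. By the Cauchy--Schwarz inequality, $\int_r^{2r}\int_N|\nabla p|\le C\sqrt{r(1+r)}$. Summing over $r=2^k$, $k\in\mathbb Z$, we obtain
\[
\int_0^\infty e^{-\lambda\tau}\int_N\big(|\nabla_xp|+|\nabla_yp|\big)\,dy\,d\tau\le C .
\]
This gives the first bound. The second follows by an integration by parts, which is justified by cutoff functions because $N$ is complete.
\end{proof}

\subsection{Existence on strictly pseudoconvex domains}
Fix a proper holomorphic embedding $\Phi$ of $M$ in a complex Euclidean space, and put
\[
\rho=|\Phi|^2,\qquad\theta=\ddc\rho,\qquad M_c=\{\rho<c\}.
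\]
From now on $a$, $a'$ and $c$ denote regular values of $\rho$. The components of $M_c$ are smooth strictly pseudoconvex domains.

\begin{theorem}[Cheng--Yau \cite{CY}]\label{thm-CY}
$M_c$ carries a complete K\"ahler--Einstein metric $\omega_c$ with bounded geometry of all orders, and $V_c/\theta^n\to\infty$ at $\partial M_c$. Let $C^{k,\alpha}$ be the H\"older spaces defined by the charts of bounded geometry, and let $C_b^\infty$ be their intersection. Then $C^\infty(\overline{M}_c)\subset C_b^\infty$. For each $G\in C_b^\infty$ there is a unique $u\in C_b^\infty$ such that $\omega_c+\ddc u$ is a metric uniformly equivalent to $\omega_c$ and
\[
(\omega_c+\ddc u)^n=e^{u+G}\omega_c^n .
\]
For any such metric and any $\lambda>0$, the operator $\lambda-\Delta:C^{k+2,\alpha}\to C^{k,\alpha}$ is an isomorphism.
\end{theorem}

This is the theory of \cite[\S\S1--4]{CY}, applied to the background metric $-\Ric(\theta)+A\theta-(n+1)\ddc\log(c-\rho)$ with $A$ large; see also \cite{vC}.

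The following comparison rests on the trace inequality, as does the second proof of the upper bound in \cite{Yuan}.

\begin{lemma}\label{lem-comp}
Let $\Omega\subset\subset M$ be open, and let $\omega$, $\omega'$ be K\"ahler--Einstein metrics on $\Omega$. If $\omega^n/\theta^n\to\infty$ at $\partial\Omega$ and $\omega'^n/\theta^n$ is bounded, then $\omega'^n\le\omega^n$.
\end{lemma}

\begin{proof}
The function $u=\log(\omega'^n/\omega^n)$ tends to $-\infty$ at $\partial\Omega$. It satisfies $\Delta_\omega u=\tr_\omega\omega'-n\ge n(e^{u/n}-1)$, so its maximum is nonpositive.
\end{proof}

\subsection{Generation of jets}
We use H\"ormander's theorem in the following familiar form.

\begin{lemma}\label{lem-jets}
Let $E$ be a holomorphic line bundle on $M$ with a singular metric $e^{-\varphi}$ whose curvature current is semipositive. Suppose that $\varphi$ is bounded and strictly plurisubharmonic near $x$. Then for all large $k$, the holomorphic sections $s$ of $K_M\otimes E^k$ with $\int_M|s|^2e^{-k\varphi}<\infty$ generate $1$-jets at $x$.
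\end{lemma}

\begin{proof}
Take coordinates centred at $x$, and a cutoff function $\xi$ with small support which equals $1$ near $x$. For large $k$ the weight $k\varphi+(n+1)\xi\log|z|^2$ is plurisubharmonic, and strictly so near $\operatorname{supp}\xi$. Given a local holomorphic section $\sigma$, solve $\bar\partial v=\bar\partial(\xi\sigma)$ in $L^2$ with this weight \cite[Th\'eor\`eme 5.1]{Dem}. Then $v$ vanishes to second order at $x$, and $s=\xi\sigma-v$ has the same $1$-jet as $\sigma$.
\end{proof}

\section{Estimates for a family of Monge--Amp\`ere equations on strictly pseudoconvex domains}\label{sec-balls}

Let $B_c(x,R)$ denote the metric ball of $\omega_c$. In this section all constants depend only on $n$. Our aim is the following result.

\begin{theorem}\label{thm-balls}
There are $\varepsilon_0,C_0>0$ with the following property. If $a<c$, $x\in M_a$, $R>0$ and
\[
\log\frac{V_a}{V_c}(x)\le\varepsilon_0e^{-C_0R},
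\]
then $B_c(x,R)\subset\overline M_a$.
\end{theorem}

\subsection{The family}
Let $N$ be the component of $M_c$ containing $x$. Let $\kappa\ge0$ be a smooth convex function which vanishes exactly on $(-\infty,a]$. Then $\chi=\kappa(\rho)$ is plurisubharmonic and lies in $C_b^\infty$. For $t\ge0$ solve on $N$
\begin{equation}\label{family}
\eta_t^n=e^{u_t-t\chi}\,\omega_c^n,\qquad\eta_t=\omega_c+\ddc u_t .
\end{equation}
By Theorem \ref{thm-CY} and the implicit function theorem, $u_t$ exists and depends smoothly on $t$ in every $C^{k,\alpha}$, and $u_0=0$. The metrics $\eta_t$ are complete, and
\[
\Ric(\eta_t)=-\eta_t+t\,\ddc\chi\ge-\eta_t .
\]
They are K\"ahler--Einstein on $M_a\cap N$. So Lemma \ref{lem-comp} gives the upper bound
\begin{equation}\label{ut-upper}
u_t(x)\le\log\frac{V_a}{V_c}(x)\quad\text{for all }t\ge0 .
\end{equation}

Below, $\Delta$, $\nabla$ and all norms refer to $\eta_t$. As in the study of variations of K\"ahler--Einstein metrics \cite{Sch,Choi}, we differentiate the equation. The function $h=h_t=\partial_tu_t$ satisfies
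\begin{equation}\label{lin}
\Delta h=h-\chi .
\end{equation}
Since $(1-\Delta)(h-\chi)=\Delta\chi\ge0$, the maximum principle gives $h\ge\chi$. Therefore
\begin{equation}\label{ut-lower}
0\le\Delta h\le h,\qquad u_t\ge t\chi .
\end{equation}
The strong maximum principle shows that $h>0$. As $\chi$ has a positive lower bound near $\partial N$, we get $\inf h>0$, and so $\log h\in C_b^\infty$.

\subsection{Gradient and Hessian estimates for the variation}

\begin{lemma}\label{lem-h1}
There is a constant $A$ such that $|\nabla\log h|^2\le A$.
\end{lemma}

\begin{proof}
Put $w=\log h$, $P=|\nabla w|^2$, $q=\chi/h\in[0,1]$ and $\mathcal L=\Delta+2\langle\nabla w,\nabla\cdot\rangle$. By \eqref{lin},
\begin{equation}\label{lapw}
\Delta w=1-q-P .
\end{equation}
Also $\mathcal Lq=\Delta\chi/h-q(1-q)\ge-1$, so that $\mathcal L(q^2)\ge2|\nabla q|^2-2$. From \eqref{bochner} and \eqref{lapw},
\[
\mathcal LP\ge2|\nabla^2w|^2-2\langle\nabla q,\nabla w\rangle-2P\ge\tfrac1n(P-1)_+^2-|\nabla q|^2-3P .
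\]
Hence $\mathcal L(P+q^2)\ge\frac1n(P-1)_+^2-3P-2$. Both $P+q^2$ and $\nabla w$ are bounded, so the Omori--Yau principle bounds $\sup(P+q^2)$ in terms of $n$.
\end{proof}

Fix $\lambda=4(1+A)$, and let $T=T_t$ be the operator of Lemma \ref{lem-res} for $\eta_t$. It preserves $C_b^\infty$. For $Q\in C_b^\infty$ with $Q\ge0$ we have
\begin{equation}\label{TQ}
T(\Delta Q)=\lambda(TQ-Q)\le\lambda TQ .
\end{equation}

\begin{lemma}\label{lem-h2}
We have $T(|\nabla^2h|^2)\le Ch^2$. If $\zeta\in C_b^\infty$, $|\zeta|\le1$ and $f=T\zeta$, then $T(|\nabla^2f|^2)\le C$.
\end{lemma}

\begin{proof}
By \eqref{ut-lower} and Lemma \ref{lem-h1}, $\Delta(h^2)\le2(1+A)h^2=\frac\lambda2h^2$. Applying $T$ to $h^2-\lambda^{-1}\Delta(h^2)\ge h^2/2$ gives $T(h^2)\le2h^2$. Next, \eqref{bochner} and \eqref{lin} give
\[
\Delta|\nabla h|^2\ge2|\nabla^2h|^2-|\nabla\chi|^2-|\nabla h|^2 .
\]
The functions $\chi$ and $h$ are nonnegative and subharmonic, so $\Delta(\chi^2)\ge2|\nabla\chi|^2$ and $\Delta(h^2)\ge2|\nabla h|^2$. Thus $Q=|\nabla h|^2+\chi^2+h^2$ satisfies $\Delta Q\ge2|\nabla^2h|^2$ and $Q\le(A+2)h^2$. The first assertion follows from \eqref{TQ}.

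For the second, note that $|f|\le1$ and $|\Delta f|\le2\lambda$, and that $|\nabla f|\le C$ by Lemma \ref{lem-res}. Write \eqref{bochner} as
\[
|\nabla^2f|^2\le\tfrac12\Delta|\nabla f|^2-\dv(\Delta f\,\nabla f)+(\Delta f)^2+|\nabla f|^2 .
\]
Now apply $T$, and use \eqref{TQ} and Lemma \ref{lem-res}.
\end{proof}

\subsection{A distance that is stable along the family}
We do not control $\partial_t\eta_t=\ddc h$ pointwise, so we cannot follow the Riemannian distance as $t$ varies. We use instead
\[
\delta_t(y,y')=\sup\big\{|T_t\zeta(y)-T_t\zeta(y')|:\zeta\in C_b^\infty,\ |\zeta|\le1\big\}.
\]

\begin{lemma}\label{lem-delta}
There is a constant $C_1$ such that, for all $y,y'\in N$ and $0\le t\le t'$:
\begin{enumerate}
\item[(a)] $\delta_0(y,y')\le C_1d_{\omega_c}(y,y')$;
\item[(b)] $|\delta_{t'}(y,y')-\delta_t(y,y')|\le C_1\big((u_{t'}-u_t)(y)+(u_{t'}-u_t)(y')\big)$;
\item[(c)] if $\delta_t(y,y')\le1/4$, then $h_t(y')\le2h_t(y)$.
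\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the first bound of Lemma \ref{lem-res}.

For (b), fix $\zeta$ and differentiate the equation $f_t-\lambda^{-1}\Delta f_t=\zeta$ in $t$. This gives
\[
\partial_tf_t=-\lambda^{-1}T\big(\langle\ddc h,\ddc f_t\rangle\big).
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem-h2},
\[
|\partial_tf_t|\le C\,T(|\nabla^2h|^2)^{1/2}\,T(|\nabla^2f_t|^2)^{1/2}\le C_1h=C_1\partial_tu_t .
\]
Integrate in $t$ and take the supremum over $\zeta$.

For (c), let $w=\log h_t$ and $f=\tanh(w-w(y))$. By \eqref{lapw} and Lemma \ref{lem-h1}, $|\Delta f|\le1+2A\le\lambda$. So $f=T\zeta$, where $\zeta=f-\lambda^{-1}\Delta f$ satisfies $|\zeta|\le2$. As $f(y)=0$, we get $|f(y')|\le2\delta_t(y,y')\le1/2$. Hence $w(y')-w(y)\le\frac12\log3<\log2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-balls}]
Put $U=\sup_{t\geq0}u_t$, $r_0=1/(8C_1)$ and $\varepsilon_1=1/(48C_1)$. We claim that
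\begin{equation}\label{step}
U(y)\le\varepsilon_1\ \text{ and }\ d_{\omega_c}(y,y')\le r_0\quad\Longrightarrow\quad U(y')\le2U(y).
\end{equation}
By (a) we have $\delta_0(y,y')\le1/8$, and by (b) the function $t\mapsto\delta_t(y,y')$ is continuous. Suppose that it is at most $1/4$ on $[0,t]$. Integrating (c) gives $u_t(y')\le2u_t(y)$. Then (b) gives
\[
\delta_t(y,y')\le\tfrac18+3C_1\varepsilon_1=\tfrac3{16}.
\]
So $\delta_t(y,y')$ never reaches $1/4$, and \eqref{step} follows.

Take $\varepsilon_0=\varepsilon_1/2$ and $C_0=r_0^{-1}\log2$, and let $k=\lceil R/r_0\rceil$. By \eqref{ut-upper} and the hypothesis, $2^kU(x)\le\varepsilon_1$. Given $y\in B_c(x,R)$, apply \eqref{step} $k$ times along a minimizing geodesic from $x$ to $y$. We obtain $U(y)\le\varepsilon_1$. By \eqref{ut-lower}, $t\chi(y)\le\varepsilon_1$ for all $t$. Hence $\chi(y)=0$, that is, $\rho(y)\le a$.
\end{proof}

\section{Local zero order estimate and proof of the main result}\label{sec-main}

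\subsection{The bound from above}
Lemma \ref{lem-comp} gives
\begin{equation}\label{upper}
V_c\le V_a\quad\text{on }M_a,\text{ whenever }c>a .
\end{equation}
So the decreasing limit $V_M=\lim_{c\to\infty}V_c$ exists. By the same lemma it does not depend on $\Phi$. In each chart $\log(V_M/\beta^n)$ is a decreasing limit of plurisubharmonic functions. Hence $V_M$ is upper semicontinuous, and either $V_M\equiv0$ or $\log V_M$ is plurisubharmonic in every chart.

\subsection{The bound from below}
We need a Chern--Levine--Nirenberg inequality \cite{CLN} that uses only Lipschitz cutoff functions.

\begin{lemma}\label{lem-CLN}
Let $(N,\omega)$ be a complete K\"ahler manifold. Let $w$ be a smooth function on $B(x,2)$ with $0\le w\le1$ and $\omega_w:=\omega+\ddc w\ge0$. Then
\[
\int_{B(x,1)}\omega_w^n\le C(n)\Vol B(x,2).
\]
\end{lemma}

\begin{proof}
Put $r_k=2-\frac{k+1}{n+1}$ and $I_k=\int_{B(x,r_k)}\omega_w^k\wedge\omega^{n-k}$ for $0\le k\le n$. For $k<n$ the form $S=\omega_w^k\wedge\omega^{n-k-1}$ is closed and positive. Let $0\le\xi\le1$ be a Lipschitz function with $\xi=1$ on $B(x,r_{k+1})$, $\xi=0$ outside $B(x,r_k)$ and $|\nabla\xi|\le n+1$. Put $\phi=1+w$. Integration by parts and the Cauchy--Schwarz inequality give
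\begin{align*}
\int\xi^2\phi\,\ddc\phi\wedge S
&=-\int\xi^2\sqrt{-1}\,\partial\phi\wedge\bar\partial\phi\wedge S-2\operatorname{Re}\int\xi\phi\sqrt{-1}\,\partial\xi\wedge\bar\partial\phi\wedge S\\
&\le\int\phi^2\sqrt{-1}\,\partial\xi\wedge\bar\partial\xi\wedge S\le4(n+1)^2I_k .
\end{align*}
Therefore $I_{k+1}\le\int\xi^2\phi\,\omega_w\wedge S\le(2+4(n+1)^2)I_k$. Now iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-wronskian}]
Constants in this proof depend only on $n$ and $m$. By homogeneity we may assume $\|s_j\|=1$ for all $j$. Fix a point $x$ with $|W|(x)\ge1$, and put
\[
v=\Vol B(x,1),\qquad\Lambda=2+v^{-1}.
\]
We first bound everything by a power of $\Lambda$, and then show that $\Lambda$ is bounded by a power of $\log\Lambda$.

\smallskip
\noindent\emph{Step 1: polynomial bounds.}
By \eqref{laps}, we may apply \eqref{mv} to $|s_j|^2$ with $p=1/m$. With the volume comparison this gives $|s_j|^{2/m}\le C/v$ on $B(x,4)$. Apply Lemma \ref{lem-grad} to the $s_j$, use \eqref{wr}, and apply the lemma again to $W$. We obtain
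\begin{equation}\label{L}
|s|,\ |\nabla s|,\ |W|,\ |\nabla W|\le L\quad\text{on }B(x,2),\qquad L:=C\Lambda^{m(n+1)/2}\ge2 .
\end{equation}

\smallskip
\noindent\emph{Step 2: the image of $F$ contains a ball of polynomial size.}
On $B=B(x,1/(2L))$ we have $|W|\ge1/2$. By \eqref{wr} and \eqref{L}, on $B$,
\[
|s|\ge L^{-n-1},\qquad\gamma\le L^{2n+4}\omega,\qquad\gamma^n\ge L^{-2n-4}\omega^n .
\]
Hence $\gamma\ge L^{-2n(n+2)}\omega$ on $B$. In particular $F:B\to\mathbb{CP}^n$ is a local biholomorphism.

A unitary change of $(s_0,\dots,s_n)$ preserves all these inequalities, so we may assume that $F(x)=[1:0:\dots:0]$. Put $r=L^{-n(n+2)-3}$. For $\zeta\in\mathbb C^n$ with $|\zeta|<r$, the path $[1:\tau\zeta]$, $0\le\tau\le1$, has Fubini--Study length at most $2|\zeta|$. Any partial lift of it starting at $x$ has length at most $2|\zeta|L^{n(n+2)}<1/(2L)$. It therefore stays in a fixed compact subset of $B$, and the whole path lifts. Thus
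\begin{equation}\label{image}
F(B)\supset\{[1:\zeta]:|\zeta|<r\}.
\end{equation}

\smallskip
\noindent\emph{Step 3: a bounded potential with definite mass.}
Put
\[
f=r^2|s_0|^2+\sum_{j=1}^n|s_j|^2,\qquad\varepsilon=r^2L^{-2n-2}.
\]
Then $f\ge\varepsilon$ on $B$, and $f\le L^2$ on $B(x,2)$. Where $f>0$ we have $m\omega+\ddc\log f=F^*\omega_{(r)}$. Here $\omega_{(r)}$ is the K\"ahler form on $\mathbb{CP}^n$ which equals $\ddc\log(r^2+|\zeta|^2)$ on $\mathbb C^n$. Define
\[
\Theta=m+\log(1+L^2/\varepsilon),\qquad w=\Theta^{-1}\log(1+f/\varepsilon).
\]
Then $\Theta\le C\log\Lambda$, and $w$ is smooth with $0\le w\le1$ on $B(x,2)$. The function $\log(f+\varepsilon)$ is a convex function of $\log f$ with derivative $f/(f+\varepsilon)$. So, where $f>0$,
\[
\omega+\ddc w\ge\Theta^{-1}\big(m\omega+\ddc\log(f+\varepsilon)\big)\ge\Theta^{-1}\frac f{f+\varepsilon}\,F^*\omega_{(r)} .
\]
By continuity $\omega+\ddc w\ge0$ everywhere. On $B$ we have $f/(f+\varepsilon)\ge1/2$, so \eqref{image} gives
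\[
\int_B(\omega+\ddc w)^n\ge(2\Theta)^{-n}\int_{|\zeta|<r}\omega_{(r)}^n=c_n(2\Theta)^{-n}.
\]
By scaling, the constant $c_n>0$ does not depend on $r$.

\smallskip
\noindent\emph{Step 4: conclusion.}
By Lemma \ref{lem-CLN} and the volume comparison, the last integral over $B$ is at most $Cv$. Hence $\Lambda\le2+C(\log\Lambda)^n$, which forces $\Lambda\le C$. By \eqref{L}, $|W|(x)\le C$.
\end{proof}

The local bound from below now follows.

\begin{theorem}\label{thm-lower}
Let $s_0,\dots,s_n\in\mathcal A_m(M)$ satisfy $\|s_j\|\le1$, and let $\ell=m(n+1)+1$. Then the following inequalities of volume forms hold on $M_c$:
\[
V_c\ge V_M\ge C(n,m)^{-1}\,|W(s_0,\dots,s_n)|^{2/\ell}.
\]
\end{theorem}

\begin{proof}
Restriction does not increase $\|s_j\|$. Apply Theorem \ref{thm-wronskian} on each component of $M_c$, and let $c\to\infty$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm-main}}
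Part (i) is contained in Theorem \ref{thm-lower}.

We prove (ii). Fix $x\in M^\circ$ and $R\ge1$. Since $V_a(x)$ decreases to $V_M(x)>0$, we can choose $a$ so that $x\in M_a$ and
\[
\log\frac{V_a}{V_M}(x)\le\varepsilon_0e^{-C_0(R+1)}.
\]
By Theorem \ref{thm-balls},
\begin{equation}\label{contain}
B_c(x,R+1)\subset\overline M_a\quad\text{for all }c>a .
\end{equation}
In particular $|\Phi|^2\le a$ on this ball. Lemma \ref{lem-grad} with $k=0$, applied to the components of $\Phi$, bounds $\tr_{\omega_c}\theta$ on $B_c(x,R)$ independently of $c$. Fix $a'>a$. By \eqref{upper}, $V_c/\theta^n$ is bounded on $\overline M_a$ uniformly for $c>a'$. Together these two bounds give a constant $C_R$, independent of $c>a'$, such that
\begin{equation}\label{equiv}
C_R^{-1}\theta\le\omega_c\le C_R\theta\quad\text{on }B_c(x,R).
\end{equation}

By the upper bound in \eqref{equiv}, the balls $B_c(x,R)$ contain a fixed $\theta$-ball around $x$. On that ball $V_M\ge C_R^{-n}\theta^n$, so $M^\circ$ is open. In a chart near $x$, the functions $\varphi_c=\log(V_c/\beta^n)$ satisfy $\det(\partial_i\partial_{\bar j}\varphi_c)=e^{\varphi_c}$. They are uniformly bounded, and their complex Hessians have uniform positive upper and lower bounds. Thus they are locally bounded in $C^{1,\alpha}$. The complex Evans--Krylov estimate \cite{Wang} and Schauder theory then bound them locally in every $C^k$. Therefore $\omega_c$ converges in $C^\infty_{loc}(M^\circ)$ to the K\"ahler--Einstein metric $\omega_M=\ddc\log V_M$, whose volume form is $V_M$.

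The set $M\setminus M^\circ=\{\log V_M=-\infty\}$ is closed and pluripolar, so $M^\circ$ is connected.

It remains to prove completeness. Suppose that $y$ is joined to $x$ by a path in $M^\circ$ of $\omega_M$-length less than $R$. The path is compact, so $y\in B_c(x,R)$ for all large $c$. By \eqref{contain} and \eqref{equiv}, $y$ belongs to
\[
\overline M_a\cap\{V_M\ge C_R^{-n}\theta^n\}.
\]
This set is compact because $V_M$ is upper semicontinuous, and it is contained in $M^\circ$. So every ball of $\omega_M$ is relatively compact in $M^\circ$, and $\omega_M$ is complete.

We prove (iii). Let $x\in M^\circ$. By (ii), Lemma \ref{lem-jets} applies with $E=K_M$ and $e^\varphi=V_M$. For large $m$, the sections $s$ of $K_M^m$ with $\int_M|s|^2V_M^{1-m}<\infty$ generate $1$-jets at $x$. By H\"older's inequality,
\begin{equation}\label{holder}
\int_M|s|^{2/m}\le\Big(\int_M|s|^2V_M^{1-m}\Big)^{1/m}\Big(\int_MV_M\Big)^{1-1/m}<\infty .
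\end{equation}
Thus $x\in M^+$.

Finally, if $M^+=M$, then (i) and (ii) give a complete K\"ahler--Einstein metric on $M$. Conversely, if $\omega$ is such a metric, then $V_c\ge\omega^n$ by Lemma \ref{lem-comp}, so $M^\circ=M$. When $\int_MV_M<\infty$, part (iii) then gives $M^+=M$. \qed

\section{Complete K\"ahler--Einstein metrics on domains and on hyperconvex manifolds}\label{sec-domains}

\subsection{Domains in Euclidean space}

\begin{proof}[Proof of Theorem \ref{thm-moment}]
Choose $m$ with $2/m\le\varepsilon$. The forms $s_0=(dz)^m$ and $s_j=z^j(dz)^m$, $1\le j\le n$, belong to $\mathcal A_m(\Omega)$. Their Wronskian vanishes nowhere, so Theorem \ref{thm-main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-finite}]
Let $\mu$ be the given volume form. Lemma \ref{lem-jets} with $e^\varphi=\mu$, followed by \eqref{holder} with $\mu$ in place of $V_M$, shows that $M^+=M$.
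\end{proof}

\subsection{The Bergman metric}

\begin{proof}[Proof of Theorem \ref{thm-bergman}]
The Bergman metric exists exactly when the space $\mathcal A_1(M)$ of square integrable holomorphic $n$-forms generates $1$-jets at every point \cite{SKob}. In that case $M^+=M$, and the first assertion follows.

It is known that the manifolds in the second assertion have a Bergman metric; see \cite{CZ}. We recall the argument. By Lemma \ref{lem-jets} with $E$ trivial, it suffices to find, for each $x$, a plurisubharmonic function on $M$ which is bounded above, and which is bounded and strictly plurisubharmonic near $x$. Only the hyperconvex case needs a construction.

Let $\psi<0$ be as in the definition of hyperconvexity. Choose $\varepsilon>0$ with $\psi(x)<-\varepsilon$, and put $K=\{\psi\le-\varepsilon\}$ and $b=1+\max_K\rho$. Choose $A>0$ with $A(\psi(x)+\varepsilon)<\rho(x)-b$. Consider the function equal to $\max\{A(\psi+\varepsilon),\rho-b\}$ on $K$ and to $A(\psi+\varepsilon)$ elsewhere. It coincides with $A(\psi+\varepsilon)$ near $\partial K$, so it is plurisubharmonic. It is bounded above, and it equals $\rho-b$ near $x$.
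\end{proof}

\begin{remark}
For $m=1$, Theorem \ref{thm-wronskian} compares the two invariant metrics. Let $\mathcal B$ be the Bergman kernel form of a complete K\"ahler--Einstein manifold $(N,\omega)$, and let $\omega_{\mathcal B}=\ddc\log\mathcal B$. Where $\mathcal B>0$,
\[
\Big(\frac{\mathcal B}{\omega^n}\Big)^{n+1}\frac{\omega_{\mathcal B}^n}{\omega^n}\le C(n).
\]
Indeed, take an orthonormal basis $(s_j)$ of $\mathcal A_1(N)$ in which $s_j$ vanishes to second order at $x$ for $j>n$. By \eqref{wr}, the left side equals $|W(s_0,\dots,s_n)|^2$ at $x$.
\end{remark}

\subsection{Domains in projective space}

\begin{proof}[Proof of Corollary \ref{cor-proj}]
The domain is Stein by Takeuchi \cite{Tak}. It is hyperconvex by Harrington \cite{Har}, who extended the result of Ohsawa--Sibony \cite{OS} for $C^2$ boundaries. So Theorem \ref{thm-bergman} applies.
\end{proof}

\section{Affine varieties}\label{sec-affine}

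\begin{proof}[Proof of Corollary \ref{cor-affine}]
A holomorphic $m$-canonical form on $M$ is integrable exactly when it has poles of order at most $m-1$ along $D$. That is, by \cite{Sakai},
\[
\mathcal A_m(M)=H^0(X,mK_X+(m-1)D).
\]
So the set $M^+_m$ where $\mathcal A_m(M)$ generates $1$-jets is Zariski open. It is the set of points of $M$ where the linear system is free and defines an immersion. The products $s_0^{k-1}s_j$ show that $M_m^+\subset M_{km}^+$. Since $M$ is Noetherian, $M^+=M_m^+$ for some $m$.

Cover $D$ by finitely many polydisc charts whose concentric half-size polydiscs still cover $D$, and in which $D$ is a union of coordinate hyperplanes. In each chart, $M$ is a product of discs and punctured discs. Apply Lemma \ref{lem-comp} on relatively compact products of discs and annuli, and pass to the limit. This shows that $V_M$ is at most the volume form of the product of the Poincar\'e metrics. The latter is integrable on the half-size polydisc, so $\int_MV_M<\infty$. The stated equivalence now follows from Theorem \ref{thm-main}, which also gives $M^+=M^\circ$.

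If $K_X+D$ is big, then by Kodaira's lemma $m(K_X+D)-D$ is the sum of a very ample divisor and an effective divisor for a suitable $m$. Hence $M^+\ne\emptyset$, and Theorem \ref{thm-main}(ii) provides the complete metric on $M^+$.
\end{proof}

\begin{remark}
Suppose that $K_X+D$ is big and that its augmented base locus lies in $D$. For any given $x\in M$, the effective divisor above can be chosen to avoid $x$, so $M^+=M$. This covers the setting of Tian--Yau \cite{TY}, where $K_X+D$ is nef, big and ample modulo $D$; see \cite{DV}. Their almost complete metric is unique, so it is complete when $M$ is affine.
\end{remark}

\begin{remark}
The set $M^\circ$ can be a nonempty proper subset of $M$. Let $H\subset\mathbb{CP}^2$ be a smooth curve of degree at least four. Let $\pi:X\to\mathbb{CP}^2$ be the blow-up of a point of $H$, with exceptional curve $E$, and let $D$ be the strict transform of $H$. Then $D$ is ample, so $M=X\setminus D$ is affine. Also $K_X+D=\pi^*(K_{\mathbb{CP}^2}+H)$ is nef and big. The divisor $mK_X+(m-1)D$ has degree $-1$ on $E$, so all its sections vanish there. For large $m$ they embed $M\setminus E=\mathbb{CP}^2\setminus H$. Hence $M^\circ=M\setminus E$, and $M$ itself has no complete K\"ahler--Einstein metric.
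\end{remark}

\end{document}
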